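\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[mathscr]{eucal}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{cora}[thma]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Ll}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\fA}{\mathfrak A}
\newcommand{\sN}{\mathscr N}
\newcommand{\sU}{\mathscr U}
\newcommand{\ca}{\curvearrowright}
\newcommand{\ve}{\varepsilon}
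\newcommand{\one}{\mathbf 1}

\title[Relative solidity, primeness and Cartan rigidity]{Relative solidity without exactness, and primeness and Cartan rigidity for acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a countable group that is hyperbolic relative to arbitrary subgroups $H_1,\ldots,H_n$. We show that $\Ll(G)$ is solid relative to the algebras $\Ll(H_i)$. This settles the relative solidity conjecture, previously known under exactness assumptions. We also show that $\Ll(G)$ is strongly solid relative to the $\Ll(H_i)$. A related argument applies to every countable acylindrically hyperbolic group $G$: the algebra $\Ll(G)$ is prime and has no Cartan subalgebra, and every free ergodic probability measure preserving action of $G$ yields a prime II$_1$ factor with a unique Cartan subalgebra. No approximation property of $G$ is used.
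\end{abstract}

\maketitle

\section{Introduction}

Negative curvature in a countable group $G$ restricts the commuting subalgebras and the normalizers in its von Neumann algebra $\Ll(G)$. Ge proved that the free group factors are \emph{prime}, i.e.\ they are not tensor products of two diffuse algebras \cite{Ge98}. Ozawa then showed that $\Ll(G)$ is \emph{solid} for every hyperbolic group $G$: diffuse subalgebras have amenable relative commutants \cite{Oza04}. Ozawa and Popa proved that the free group factors are \emph{strongly solid}: the normalizer of a diffuse amenable subalgebra generates an amenable algebra \cite{OP10}. Chifan and Sinclair extended this to hyperbolic groups \cite{CS13}, and Popa and Vaes obtained uniqueness of the Cartan subalgebra for all free ergodic probability measure preserving (pmp) actions of non-elementary hyperbolic groups \cite{PV14}.

These theorems on hyperbolic groups rely on approximation properties, namely exactness for solidity and weak amenability for normalizers. A relatively hyperbolic group need not have either, since its peripheral subgroups are arbitrary. For free products one can use instead the deformation of Ioana, Peterson and Popa \cite{IPP08,CH10,Ioa15,Vae14}, but that deformation has no analogue for the many relatively hyperbolic groups with property (T).

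In this paper we work with states on a boundary crossed product that are central for a given subalgebra, and we need neither approximation properties nor deformations. We locate commuting subalgebras and normalizers for all relatively hyperbolic groups, and we prove primeness and Cartan rigidity for all acylindrically hyperbolic groups.

\section{Main results}

All groups $G$ are countable and all tracial von Neumann algebras have separable predual. Peripheral families are finite and nonempty; a hyperbolic group is hyperbolic relative to the trivial subgroup. We write $\prec$ for Popa's intertwining relation (Section \ref{sec:popa}). Our starting point is the following conjecture, which goes back to work of Ozawa and is stated by Ariza Mejia, Amaraweera, Chifan and Khan in \cite[Conjecture 2.1]{AACK25}.

\begin{conjecture}\label{conj}
Suppose $G$ is hyperbolic relative to $\{H_1,\ldots,H_n\}$, and put $\M=\Ll(G)$. If $0\ne p\in\M$ is a projection and the relative commutant of $\A\subseteq p\M p$ has no amenable direct summand, then $\A\prec_\M\Ll(H_i)$ for some $i$.
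\end{conjecture}

The main theorem of \cite{AACK25} confirms this when the $H_i$ are exact and residually finite. Chifan, Toyosawa and Yang \cite{CTY26} removed residual finiteness for finitely generated $G$, by proving that $G$ is biexact relative to the $H_i$ when these are exact. We prove the conjecture in full, also for crossed products.

\begin{thma}\label{thmA}
Let $G$ be hyperbolic relative to $\{H_1,\ldots,H_n\}$, let $G\ca\B$ be a trace preserving action on an amenable tracial von Neumann algebra, and put $\M=\B\rtimes G$. Let $0\neq p\in\M$ be a projection and let $\A\subseteq p\M p$ be a von Neumann subalgebra such that $\A'\cap p\M p$ has no amenable direct summand. Then $\A\prec_\M\B\rtimes H_i$ for some $i$. In particular, Conjecture \ref{conj} is true.
\end{thma}

For the group von Neumann algebra we also control normalizers.

\begin{thma}\label{thmB}
Let $G$ be hyperbolic relative to $\{H_1,\ldots,H_n\}$ and put $\M=\Ll(G)$. Let $0\ne p\in\M$ be a projection and let $\A\subseteq p\M p$ be an amenable von Neumann subalgebra. Then $\A\prec_\M\Ll(H_i)$ for some $i$, or $\sN_{p\M p}(\A)''$ is amenable.
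\end{thma}

\begin{cora}\label{corC}
Let $G$ be hyperbolic relative to $\{H_1,\ldots,H_n\}$. If every $\Ll(H_i)$ is solid, then $\Ll(G)$ is solid. If every $H_i$ is amenable, then $\Ll(G)$ is strongly solid.
\end{cora}

We do not prove a crossed product version of Theorem \ref{thmB}, because the norm estimate in Lemma \ref{compact} uses scalar Fourier coefficients.

\vskip 0.07in
Both \cite{AACK25} and \cite{CTY26} contain primeness theorems for classes of exact relatively hyperbolic groups. Chifan, Kida and Pant conjectured that $\Ll(G)$ is prime for every acylindrically hyperbolic group \cite[Conjecture 8.2]{CKP16}. This class \cite{Osi16} contains the non-elementary groups that are hyperbolic relative to proper subgroups, all but finitely many mapping class groups of punctured closed surfaces, and ${\rm Out}(\mathbb F_n)$ for $n\geq2$. Osin, Toyosawa and Yang recently showed that all these groups are properly proximal \cite{OTY26}. By \cite{BIP21}, this gives uniqueness of \emph{weakly compact} Cartan subalgebras. Our next theorem proves the primeness conjecture and removes the weak compactness assumption. Recall that $\A\subseteq\M$ is \emph{regular} if $\sN_\M(\A)''=\M$.

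\begin{thma}\label{thmD}
Let $G$ be acylindrically hyperbolic, let $G\ca\B$ be a trace preserving action on any tracial von Neumann algebra, and put $\M=\B\rtimes G$. Let $\A\subseteq\M$ be a regular von Neumann subalgebra. If $\A$ is amenable relative to $\B$, or if $\A'\cap\M\nprec_\M\B$, then $\A\prec_\M\B$.
\end{thma}

\begin{cora}\label{corE}
Let $G$ be acylindrically hyperbolic.
\begin{enumerate}
\item $\Ll(G)$ is prime and has no diffuse amenable regular subalgebra. In particular, it has no Cartan subalgebra.
\item For every free ergodic pmp action $G\ca Y$, the factor $L^\infty(Y)\rtimes G$ is prime, and $L^\infty(Y)$ is its only Cartan subalgebra up to unitary conjugacy.
\end{enumerate}
\end{cora}

We briefly describe the proofs and their sources. Compactifications that are small at infinity were brought to this subject by Ozawa \cite{Oza04,Oza06}, and central states on the associated algebras are used in \cite{BC15,BIP21,DKEP23}. For Theorem \ref{thmA} we split such a state over the two parts of Bowditch's compactification of a fine graph. The vertices give an intertwining into a peripheral subalgebra. On the Gromov boundary the action is amenable whatever the peripheral subgroups are \cite{Oza06}, so this part generates an injective von Neumann algebra. This replaces exactness.

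The other two theorems use a Cotlar identity, modelled on the one that Mei and Ricard found for free Hilbert transforms \cite{MR17}. In Theorem \ref{thmB} it shows that the $\A$-central states form a \emph{norm separable} set. The normalizer then fixes one of them, by a standard variant of the Ryll-Nardzewski theorem \cite{RN67,NP75}. In Theorem \ref{thmD} we use Balasubramanya's action on a quasi-tree \cite{Bal17}. The Cotlar identity gives a form of north--south dynamics for the action of $\sU(\A)$ on states, and the uniqueness of the mean on weakly almost periodic functions then produces a state fixed by the normalizer.

\section{Preliminaries on groups}

In this section $G$ acts on a connected hyperbolic graph $\Gamma$ whose vertex set $V$ contains $G$ as an orbit. We put $|a|=d(1,a)$ and denote by $(a|b)$ the Gromov product at $1$. We fix an integer $\delta\geq1$ such that geodesic triangles are $\delta$-thin, in the tripod sense, and $(a|c)\geq\min\{(a|b),(b|c)\}-\delta$ for all $a,b,c$. Any vertex $c$ on a geodesic $[a,b]$ satisfies $|c|\geq(c|a)\geq(a|b)$. We also have
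\begin{equation}\label{legs}
(h|ha)+(h^{-1}|a)=|h|\quad\text{for all }h,a\in G.
\end{equation}

\subsection{Fine graphs and angles}\label{sec:fine}
Let $G$ be hyperbolic relative to $\{H_1,\ldots,H_n\}$. By \cite{Bow12,Hru10}, $G$ acts on a connected hyperbolic simplicial graph $\Gamma$ with finite edge stabilizers and finitely many orbits of edges, and every infinite vertex stabilizer is conjugate to some $H_i$. The graph is \emph{fine}: each edge lies on finitely many circuits of any given length. Each $H_i$ is almost malnormal. We fix a vertex $v_0$ and, for every $g\in G$, attach a new vertex $g$ to $gv_0$ by an edge. The above properties persist, and now $G\subseteq V$ consists of vertices of valence one.

Enumerate the $G$-orbits of pairs of distinct edges with a common vertex, and give the pairs in the $j$-th orbit length $j$. This induces a path metric on the set of edges at each vertex. These metrics are $G$-invariant, and the cardinality of their balls is bounded in terms of the radius, since edge stabilizers are finite and there are finitely many edge orbits. For vertices $a,b\neq v$, let $D_v(a)$ be the set of initial edges of geodesics from $v$ to $a$, and put
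$$\angle_v(a,b)={\rm diam}\,(D_v(a)\cup D_v(b)).$$
Angles satisfy the triangle inequality, and they vanish at vertices $v\in G$. Let
$$V_\theta=\{a\in V:\angle_v(1,a)\leq\theta\text{ for all }v\neq1,a\}.$$
The following facts are standard; compare \cite{Bow12,Bar17}.

\begin{lemma}\label{angles}
There is $\theta_0>0$ with the following properties.
\begin{enumerate}
\item If some geodesic from $a$ to $b$ misses $v$, then $\angle_v(a,b)\leq\theta_0$.
\item If $\angle_v(1,a)>\theta_0$ and $w\neq v$ lies on a geodesic $[1,v]$, then $D_w(a)=D_w(v)$.
\item For $\theta\geq\theta_0$, the set $V_\theta$ contains every geodesic from $1$ to any of its points. The number of points of $V_\theta$ in a ball of $\Gamma$ is bounded in terms of $\theta$ and the radius.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider a geodesic triangle with vertices $v,a,b$ whose side $[a,b]$ misses $v$; we allow $a=b$. The vertex of $[v,a]$ at distance $\min\{\delta+1,d(v,a)\}$ from $v$ is joined to one of the other sides by a path of length at most $\delta$ that misses $v$. The same holds for $[v,b]$. Hence the initial edges of $[v,a]$ and $[v,b]$ coincide or lie on a circuit of length at most $8\delta+4$. By fineness there are finitely many orbits of such pairs of edges.

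(2) By (1) all geodesics from $1$ to $a$ contain $v$, and therefore so do all geodesics from $w$ to $a$.

(3) Let $a\in V_\theta$ and $w\in[1,a]$. If $\angle_v(1,w)>\theta_0$, then $v\in[1,w]$ and $D_v(w)\subseteq D_v(a)$, so $\angle_v(1,w)\leq\theta$. Thus $w\in V_\theta$. Next, a geodesic ending in $V_\theta$ leaves each of its vertices $v\neq1$ along an edge within distance $\theta$ of any fixed edge in $D_v(1)$. So there are boundedly many choices at each step.
\end{proof}

By (1), the number $\theta_g=\sup_{v\neq 1,g}\angle_v(1,g)$ is finite for every $g\in G$. We will need a version of Haagerup's inequality \cite{Haa79} on $V_\theta$.

\begin{lemma}\label{haagerup}
Let $\theta\geq\theta_0$. The sets $S_m=\{h\in G\cap V_\theta:|h|=m\}$ are finite, and there is $C>0$ such that for all $m\geq0$ and all nonnegative $\eta,\zeta\in\ell^2G$,
$$\sum_{h\in S_m}\Big(\sum_{a\in G}\eta(a)\zeta(ha)\Big)^2\leq C(m+1)^2\|\eta\|^2\|\zeta\|^2.$$
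\end{lemma}

\begin{proof}
Finiteness follows from Lemma \ref{angles}(3). Assume $m\geq1$, and split the inner sum according to $j=\lfloor(h|ha)\rfloor\in\{0,\ldots,m\}$. By \eqref{legs} and the Cauchy--Schwarz inequality, the left side is at most
$$(m+1)\sum_{j=0}^m\sum_{a,b\in G}\eta(a)^2\zeta(b)^2\,\#\{h\in S_m:(h|b)\geq j,\ (h^{-1}|a)\geq m-j-1\}.$$
Fix $j,a,b$. For $h$ in the last set, choose an edge $e$ of $[1,h]$ containing its $j$-th vertex. The endpoints of $e$ lie in $V_\theta$, within $\delta+1$ of a fixed vertex of $[1,b]$. Since $h^{-1}\in V_\theta$, the endpoints of $h^{-1}e$ lie in $V_\theta$, within $\delta+2$ of a fixed vertex of $[1,a]$. So there are boundedly many possibilities for $(e,h^{-1}e)$, and hence for $h$.
\end{proof}

\begin{lemma}\label{amen}
There are Borel maps $\mu_m:\partial\Gamma\to{\rm Prob}(G)$ such that, for every $g\in G$, we have $\sup_\xi\|\mu_m(g\xi)-g\mu_m(\xi)\|_1\to0$.
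\end{lemma}

\begin{proof}
Maps with this property and with values in ${\rm Prob}(V)$ are constructed in \cite[Lemma 8]{Oza06}, for any group acting on a fine hyperbolic graph with finite quotient. For $v\in V$, the set of initial oriented edges of geodesic rays from $v$ to $\xi$ is finite, nonempty and Borel in $\xi$ \cite[Section 2]{Oza06}. Spread the mass at $v$ uniformly over this set. Since edge stabilizers are finite, there is an equivariant map from oriented edges to ${\rm Prob}(G)$, and we compose with it.
\end{proof}

\subsection{An algebra of functions on the compactified graph}\label{sec:F}
Let $\F$ be the set of functions $f:V\to\mathbb C$ for which there are $C,\kappa>0$ and $\theta\geq\theta_0$ such that
\begin{enumerate}
\item[(F1)] $|f(a)-f(b)|\leq Ce^{-\kappa(a|b)}$ for all $a,b\in V$;
\item[(F2)] $f(a)=f(v)$ whenever $\angle_v(1,a)>\theta$.
\end{enumerate}
By (F1), each $f\in\F$ extends by taking limits to $X=V\cup\partial\Gamma$.

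\begin{proposition}\label{algebra}
The set $\F$ is a $G$-invariant unital $*$-subalgebra of $\ell^\infty V$. Moreover:
\begin{enumerate}
\item For $f\in\F$ and $g\in G$, the function $a\mapsto f(ag)-f(a)$ belongs to $c_0(G)$.
\item Evaluation identifies $X$ with the spectrum of the norm closure of $\F$. The resulting compact topology is metrizable and induces the usual Borel structure on $\partial\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Clearly $\F$ is a unital $*$-algebra. It is invariant because a change of base point changes Gromov products by a bounded amount, and $\angle_v(1,a)>\theta+\theta_g$ implies $\angle_v(g,a)>\theta$.

(1) If $\angle_v(1,a)>\theta+\theta_g$, then $\angle_v(1,ag)>\theta$, so $f(ag)=f(v)=f(a)$. Thus the function is supported in $V_{\theta+\theta_g}$, which meets balls in finite sets. Now use (F1) and $(a|ag)\geq|a|-|g|$.

(2) Every character is the limit along some ultrafilter on $V$. Choose a geodesic $[1,a]$ for every $a\in V$. If the initial segments of every length stabilize along the ultrafilter, they define a ray, and by (F1) the character is evaluation at its endpoint. Otherwise there is a longest initial segment that stabilizes, ending at a vertex $v$. Along the ultrafilter we then have $a=v$ or $\angle_v(1,a)\to\infty$, so by (F2) the character is evaluation at $v$.

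It remains to find countably many functions in $\F$ that separate the points of $X$. The Borel statement then follows, since the Polish space $\partial\Gamma$ maps continuously and injectively into $X$.

Fix an integer $\theta\geq2\theta_0$. Let $r(a)=a$ for $a\in V_\theta$. Otherwise let $r(a)$ be the vertex $v$ closest to $1$ with $\angle_v(1,a)>\theta$; all such vertices lie on every geodesic $[1,a]$. By Lemma \ref{angles}(2), $\angle_v(1,a)>\theta$ implies $r(a)=r(v)$. Write $[a|b]=(a|b)$ for $a\neq b$ and $[a|a]=\infty$. This still satisfies the hyperbolicity inequality. We claim that
\begin{equation}\label{fibres}
\begin{aligned}
r(a)=r(b)&\ \Longrightarrow\ [a|b]\geq|r(a)|,\\
r(a)\neq r(b)&\ \Longrightarrow\ [a|b]\leq\max\{|r(a)|,|r(b)|\}.
\end{aligned}
\end{equation}
The first line is clear. For the second, suppose that $v=r(a)$ and $w=r(b)$ are distinct and $|v|\leq|w|<(a|b)$. Then $a,b\notin\{v,w\}$ and $[a,b]$ misses $w$, so $\angle_w(1,a)>\theta-\theta_0\geq\theta_0$. Hence $v$ and $w$ lie on $[1,a]$, in this order. Lemma \ref{angles}(2) gives $D_v(a)=D_v(w)=D_v(b)$. Thus $\angle_v(1,b)>\theta$, contradicting $r(b)=w$.

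Now define
$$\beta(a,b)=\sup\big\{\min\{[a|a'],[b'|b]\}:r(a')=r(b')\big\}.$$
Then $\beta(a,b)\geq(a|b)$, and $\beta(a,b)=\infty$ if $r(a)=r(b)$. Suppose that $\beta(a,b)>t$ and $\beta(b,c)>t$, as witnessed by pairs $(a',b')$ and $(b'',c')$. If $r(b')=r(b'')$, then $\beta(a,c)\geq t$. Otherwise, since $[b'|b'']\geq t-\delta$, by \eqref{fibres} and symmetry we may assume $|r(b')|\geq t-\delta$. Then $[a'|b']\geq t-\delta$, so $[a|b'']\geq t-3\delta$. In both cases $\beta(a,c)\geq t-3\delta$.

Choose $\kappa>0$ with $e^{3\kappa\delta}\leq2$. The symmetric function $q=e^{-\kappa\beta}$ satisfies $q(a,c)\leq2\max\{q(a,b),q(b,c)\}$. Frink's lemma \cite{Fri37} gives a pseudometric $\rho_\theta$ on $V$ with $q/4\leq\rho_\theta\leq q$. Each function $\rho_\theta(c,\cdot)$, $c\in V$, satisfies (F1) and (F2).

We show that these functions separate points as $\theta$ and $c$ vary. Let $x\neq y$ in $X$. Let $a_m,b_m$ be the $m$-th vertices of geodesics from $1$ to $x,y$, where a sequence is eventually constant if the endpoint is a vertex. Fix $t>\sup_m(a_m|b_m)+2\delta$. By Lemma \ref{angles}(1) we can choose $\theta$ so that all the angles $\angle_v(1,a_m)$ and $\angle_v(1,b_m)$ with $|v|<t$ are at most $\theta-\theta_0$.

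Suppose that $a_m\neq b_m$ and $\beta(a_m,b_m)>t$, with witnesses $a',b'$ and $v=r(a')=r(b')$. By \eqref{fibres} and the choice of $t$, we have $|v|<t$. If $a'\neq v$, then $[a_m,a']$ misses $v$, so $\angle_v(1,a_m)>\theta-\theta_0$, which is excluded. Hence $a'=v$, and $[a_m|v]>|v|$ forces $a_m=v$. Likewise $b_m=v$, a contradiction. So $\rho_\theta(a_m,b_m)\geq e^{-\kappa t}/4$ for large $m$. Both sequences are $\rho_\theta$-Cauchy, so $\rho_\theta(a_m,\cdot)$ separates $x$ from $y$ for large $m$.
\end{proof}

\subsection{Shadows in quasi-trees}\label{sec:shadows}
Now let $G$ be acylindrically hyperbolic. By \cite{Bal17}, $G$ has a Cayley graph $\Gamma$, in general of infinite valence, which is a quasi-tree and on which the action is non-elementary and acylindrical. Acylindricity means that for every $s$ there are $D,C_0$ such that at most $C_0$ elements move both of two given points at distance at least $D$ by at most $s$. The boundary $\partial\Gamma$ is uncountable.

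In a quasi-tree, a path passes uniformly close to every point of a geodesic joining its endpoints \cite{Man05,Ker20}. Applying this to a concatenation of geodesics and enlarging $\delta$, we get
\begin{equation}\label{chain}
(a_0|a_m)\geq\min_{1\leq j\leq m}(a_{j-1}|a_j)-\delta\quad\text{for all $m\ge1$ and }a_0,\ldots,a_m\in G.
\end{equation}
For an integer $R\geq1$, consider the equivalence relation on $\{a\in G:|a|\geq R\}$ generated by the pairs with $(a|b)\geq R$. For $\xi\in\partial\Gamma$, the \emph{shadow} $O_R=O_R(\xi)$ is the class that contains the tails of the sequences converging to $\xi$. Shadows decrease with $R$. We have $(a|b)\geq R-\delta$ for $a,b\in O_R$, and $(a|b)<R$ for $a\in O_R$, $b\notin O_R$. Two distinct boundary points have disjoint shadows for large $R$.

Let $\mathcal S\subseteq\ell^\infty G$ be the unital $*$-algebra generated by the indicator functions of all left translates of all shadows. For each $f\in\mathcal S$ there is $R$ such that $f(a)=f(b)$ whenever $(a|b)\geq R$. We write $B_r=\{a\in G:|a|\leq r\}$, and $G_\xi$ for the stabilizer of $\xi$.

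\begin{lemma}\label{shadows}
There are integers $D,C_0$ such that the following hold for every $\xi\in\partial\Gamma$.
\begin{enumerate}
\item If $L\geq R+D$ and $a,b\in G$, then at most $C_0(1+d(a,b))^2$ elements $h$ satisfy $a\notin hO_R$ and $b\in hO_L$.
\item If $L\geq R+D$ and $f\in\mathcal S$, then $f$ is constant on $hO_L$ for all but finitely many $h$ with $h^{-1}\notin O_R$.
\item Given $r$, for all large $L$ we have $\{s\in B_r:sO_L\cap O_L\neq\emptyset\}\subseteq G_\xi$.
\item For all $R,L$ there is $g\in G$ with $g^{\pm1}(G\setminus O_R)\subseteq O_L$.
\end{enumerate}
Moreover, $G_\xi$ is finite for all but countably many $\xi$.
\end{lemma}

\begin{proof}
Let $z_R$ be the $R$-th vertex of a geodesic from $1$ to a point of $O_R$. By thinness of triangles, every geodesic from $O_R$ to $G\setminus O_R$ passes within $4\delta$ of $z_R$.

(1) For such an $h$, both $hz_R$ and $hz_L$ lie within $4\delta$ of vertices of a fixed geodesic $[a,b]$. Since $d(z_R,z_L)\geq L-R$, acylindricity bounds the number of $h$ for each pair of vertices.

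(2) We may assume that $f$ is the indicator function of a translated shadow. Let $c$ be the corresponding translate of its vertex $z_{R'}$. If $f$ is not constant on $hO_L$, then $h^{-1}c$ is within $4\delta$ of a geodesic $[a,a']$ with $a,a'\in O_L$. So $(h^{-1}c|a)\geq L-5\delta$, and $c\in hO_{L-5\delta}$. As $1\notin hO_R$, the claim follows from (1) after increasing $D$ by $5\delta$.

(3) The sets in question decrease with $L$, and their intersection is $G_\xi\cap B_r$. So it suffices to show that one of them is finite. Put $L=2r+1+D+\delta$ and fix $c\in O_L$. If $s\in B_r$ and $a,sa\in O_L$, then $(s^{-1}c|a)\geq L-\delta-r$. Thus $c\in sO_{r+1+D}$, while $1\notin sO_{r+1}$, and (1) applies.

(4) Pairs of fixed points of loxodromic elements are dense in $\partial\Gamma\times\partial\Gamma$ \cite[Section 7.4]{DSU17}. So there is $g$ with $g,g^{-1}\in O_{R+L}$. For $a\notin O_R$, \eqref{legs} gives $(g|ga)>|g|-R\geq L$, so $ga\in O_L$. The same applies to $g^{-1}$.

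Finally, only countably many boundary points are fixed by a loxodromic element. For any other $\xi$, the group $G_\xi$ has bounded orbits by \cite[Theorem 1.1]{Osi16}. It is then finite, by the proof of (3).
\end{proof}

\section{Preliminaries on von Neumann algebras}

Let $\M=\B\rtimes G$, with trace $\tau$ and canonical unitaries $\lambda_g$. Let $\M_0$ be the $*$-algebra of finite sums $x=\sum_hx_h\lambda_h$ with $x_h\in\B$. We write $\widehat x$ for $x$ viewed in $L^2(\M)$. We fix a free ultrafilter $\omega$ on $\mathbb N$.

\subsection{Intertwining}\label{sec:popa}
For $\A\subseteq p\M p$ and $\Q\subseteq\M$, Popa's theorem \cite{Pop06b} says that $\A\nprec_\M\Q$ if and only if there are $u_n\in\sU(\A)$ with $\|E_\Q(xu_ny)\|_2\to0$ for all $x,y\in\M$. We call a bounded sequence in $\M$ \emph{null} if each of its Fourier coefficients tends to $0$ in $\|\cdot\|_2$. Thus $\A\nprec_\M\B$ if and only if $\sU(\A)$ contains a null sequence. A null sequence stays null when multiplied by fixed elements of $\M$.

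We use the following well-known consequence of the control of quasi-normalizers in \cite{Pop06b,IPP08}; see \cite[Theorem 4.10 and the proof of Theorem 5.2]{AACK25}.

\begin{lemma}\label{malnormal}
Let $H<G$ be almost malnormal and let $\Q\subseteq p\M p$. If $\Q\prec_\M\B\rtimes H$ and $\Q\nprec_\M\B$, then $\sN_{p\M p}(\Q)''\prec_\M\B\rtimes H$.
\end{lemma}

Following \cite{OP10}, $\A\subseteq\M$ is \emph{amenable relative to} $\B$ if $\langle\M,e_\B\rangle$ has an $\A$-central state that extends $\tau$.

\subsection{Central functionals}\label{sec:central}
Let $f\in\ell^\infty G$ act on $L^2(\M)$ by $f\,\widehat{b\lambda_a}=f(a)\widehat{b\lambda_a}$. This operator commutes with the left and right actions of $\B$, and $f\lambda_h=\lambda_hf(h\,\cdot)$. For a left invariant unital $*$-subalgebra $\mathcal C\subseteq\ell^\infty G$, let $\fA_0$ be the linear span of $\M_0\mathcal C$. Its norm closure $\fA=\fA(\mathcal C)$ is a C$^*$-subalgebra of $\langle\M,e_\B\rangle$.

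A vector $\eta$ in a representation of $\fA$ is \emph{subtracial} if $\|x\eta\|\leq\|x\|_2$ for all $x\in\M_0$, and \emph{tracial} if equality always holds. The closed span of the subtracial vectors is invariant under $\M_0$ and its commutant, so the projection $z$ onto it is central in $\M_0''$. On this span the representation of $\M_0$ extends to a normal representation of $\M$. This defines $x\eta$ for $x\in\M$. If $\eta$ is subtracial, then so is $u\eta$ for every contraction $u\in\M$. We will often use that for subtracial $\zeta$, arbitrary $\eta$ and $x\in\M_0$,
\begin{equation}\label{subtr}
|\langle x\eta,\zeta\rangle|=|\langle\eta,x^*\zeta\rangle|\leq\|x\|_2\|\eta\|.
\end{equation}

In the universal representation we obtain a normal embedding $\M\subseteq z\fA^{**}z$. For $\psi\in(z\fA^{**}z)_*\subseteq\fA^*$ and $u\in\M$, put $u\cdot\psi=\psi(u^*\cdot u)$. This defines an isometric action of $\sU(\M)$. Write $\varphi_{\eta,\zeta}(T)=\langle T\eta,\zeta\rangle$ and $\varphi_\eta=\varphi_{\eta,\eta}$. Then $u\cdot\varphi_{\eta,\zeta}=\varphi_{u\eta,u\zeta}$ for subtracial $\eta,\zeta$.

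For a projection $p\in\M$, let $\Sigma_p$ be the weak$^*$ compact convex set of positive functionals on $\fA$ that agree with $\tau(p\,\cdot)$ on $\M_0$. The group $\sU(p\M p)$ acts on $\Sigma_p$ by affine isometries. These are weak$^*$ continuous by Kaplansky's theorem, since $|(u\cdot\varphi)(T)-\varphi(x^*Tx)|\leq2\|T\|\|u-x\|_2$ for contractions $x\in\M_0$. We call $\varphi\in\Sigma_p$ \emph{$\Q$-central} if it is fixed by $\sU(\Q)$, where $\Q\subseteq p\M p$. A functional in $\Sigma_p$ that is fixed by a subgroup $\mathcal G\leq\sU(p\M p)$ is $\mathcal G''$-central, because the centralizer of a normal positive functional is a von Neumann algebra.

\begin{lemma}\label{right}
Let $u_n\in\sU(p\M p)$ and let $\eta=(\widehat{u_n})$ in the Hilbert space ultrapower $L^2(\M)^\omega$. Suppose that $(f(\cdot\,g)-f)\eta=0$ for all $f\in\mathcal C$ and $g\in G$. Then $\varphi_\eta\in\Sigma_p$, and $\varphi_{\eta w}=\varphi_\eta$ for all $w\in\sU(p\M p)$. In particular, $\varphi_\eta$ is central for every subalgebra of $p\M p$ that commutes with all $u_n$.
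\end{lemma}

\begin{proof}
Clearly $\varphi_\eta\in\Sigma_p$. For $T\in\fA_0$ and $x\in\M_0$, the hypothesis gives $T(\eta x)=(T\eta)x$. Hence $\langle T(\eta x),\eta x\rangle=\langle T\eta,\eta xx^*\rangle$. Let $x$ tend to $w$ in $\|\cdot\|_2$ within the unit ball, and use $\|\eta y\|\leq\|y\|_2$ for $y\in\M$.
\end{proof}

\subsection{A Cotlar identity}
For $f,k\in\ell^\infty G$ and $x\in\M_0$, put
$$m_f(x)=\sum_hf(h)x_h\lambda_h,\qquad m'_k(x)=\sum_hk(h^{-1})x_h\lambda_h.$$
Let $\sigma_h(a)=(f(ha)-f(h))(k(a)-k(h^{-1}))$. Expanding this product gives the following identity of operators on $L^2(\M)$:
\begin{equation}\label{cotlar}
\Delta_{f,k}(x):=fxk-m_f(x)k-fm'_k(x)+m'_km_f(x)=\sum_hx_h\lambda_h\sigma_h.
\end{equation}
By \eqref{legs}, if $h$ is long then $ha$ is close to $h$, or $a$ is close to $h^{-1}$, as seen from $1$. So $\sigma_h$ is small for the functions considered in Section 3.

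\section{Structural results for relatively hyperbolic groups}

In this section $G$ is hyperbolic relative to $\{H_1,\ldots,H_n\}$, and $\fA=\fA(\F|_G)$ with $\F$ as in Section \ref{sec:F}.

\subsection{Relative solidity}

\begin{proposition}\label{dichotomy}
Assume that $\B$ is amenable. If $\Q\subseteq p\M p$ admits a $\Q$-central $\varphi\in\Sigma_p$, then $\Q$ is amenable or $\Q\prec_\M\B\rtimes H_i$ for some $i$.
\end{proposition}

\begin{proof}
Assume that $\Q\nprec_\M\B\rtimes H_i$ for all $i$. Then $\Q\nprec_\M\B\rtimes H$ for every vertex stabilizer $H$, including the finite ones. Let $(\Hh,\eta)$ be the GNS representation of $\varphi$, and let $\mathcal R=\fA''\subseteq\mathbb B(\Hh)$. By Proposition \ref{algebra}, $C(X)$ acts on $\Hh$. The action extends to a covariant representation of the bounded Borel functions on $X$, with values in $\mathcal R\cap\B'$.

We first show that $\one_V$ acts as $0$. Fix $v\in V$ with stabilizer $H$, and put $e=\one_{\{v\}}$. For $x\in\M_0$ we have $exe=eE_{\B\rtimes H}(x)$. Since $\one_{Gv}$ is central in $\mathcal R$, for every finite set $F\subseteq G$ we get
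$$\|ex\eta\|\leq\sum_{g\in F}\|E_{\B\rtimes H}(x\lambda_g)\|_2+\|x\|\,\|\one_{Gv\setminus Fv}\eta\|.$$
By Kaplansky's theorem this holds for all $x\in\M$. For $x\in\sU(\Q)$ the left side equals $\|e\eta\|$, by centrality. The right side can be made arbitrarily small, by choosing first $F$ and then $x$. So $e\eta=0$ for every $v$. As $\one_V$ is central and $\eta$ is cyclic, $\one_V=0$.

Next we show that $\mathcal R$ is injective. The vectors $fx\eta$ with $f\in\F$, $x\in\M_0$ are total, and $\|bfx\eta\|\leq\|f\|\|x\|\|b\|_2$ for $b\in\B$. So $\B$ acts normally. By \cite{Con76}, $\B$ is hyperfinite. Hence $\mathcal R_0=(\B\cup C(X))''$ is injective, and so is $\mathcal R_0'$. The algebra $\mathcal R_0'$ is normalized by the $\lambda_g$ and contains the Borel functions in its center. With $\mu_m$ as in Lemma \ref{amen}, define
$$\Phi_m(T)=\sum_{g\in G}\mu_m(\cdot)(g)\,\lambda_gT\lambda_g^*,\qquad T\in\mathcal R_0'.$$
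Since $\one_V=0$, these are unital completely positive maps on $\mathcal R_0'$ that fix $\mathcal R'$. For $s\in G$,
$$\|\lambda_s\Phi_m(T)\lambda_s^*-\Phi_m(T)\|\leq\|T\|\sup_{\xi\in\partial\Gamma}\|s\mu_m(s^{-1}\xi)-\mu_m(\xi)\|_1\longrightarrow0.$$
Any point-ultraweak cluster point of $(\Phi_m)$ is therefore a conditional expectation onto $\mathcal R'$. So $\mathcal R'$ is injective, and hence so is $\mathcal R$.

The normal representation of $\M$ from Section \ref{sec:central} maps $\Q$ into the injective algebra $p\mathcal Rp$. Composing $\varphi_\eta$ with a conditional expectation $\mathbb B(p\Hh)\to p\mathcal Rp$ gives a $\Q$-central positive functional on $\mathbb B(p\Hh)$ that equals $\tau$ on $\Q$. Thus $\Q$ is amenable \cite{Con76}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We may assume that $\A\nprec_\M\B$, so that $\sU(\A)$ contains a null sequence. By Proposition \ref{algebra}(1), Lemma \ref{right} applies to this sequence. Hence $\Q=\A'\cap p\M p$ admits a central functional in $\Sigma_p$. By Proposition \ref{dichotomy}, $\Q\prec_\M\B\rtimes H_i$ for some $i$. We have $\Q\nprec_\M\B$, since $\B$ is amenable and $\Q$ has no amenable direct summand. As $\A\subseteq\sN_{p\M p}(\Q)''$, Lemma \ref{malnormal} completes the proof.
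\end{proof}

\subsection{Normalizers of amenable subalgebras}
In this subsection $\B=\mathbb C$. Then $\fA$ is separable, by Proposition \ref{algebra}(2).

\begin{lemma}\label{compact}
Let $f,k\in\F$, and let $(x_n)$ be a null sequence in $\M_0$. Then $\|\Delta_{f,k}(x_n)\|\to0$.
\end{lemma}

\begin{proof}
Choose constants $C,\kappa,\theta$ that work for both $f$ and $k$. By (F1) and \eqref{legs}, $\|\sigma_h\|_\infty\leq C^2e^{-\kappa|h|}$.

We claim that $\sigma_h=0$ unless $h\in V_{2\theta}$. Suppose that $\angle_v(1,h)>2\theta$, and let $a\in G$. Since $v\notin G$, we have $v\neq ha$. If $\angle_v(1,ha)>\theta$, then $f(ha)=f(v)=f(h)$. Otherwise $\angle_v(h,ha)>\theta$. Translating by $h^{-1}$, we then get $k(a)=k(h^{-1}v)=k(h^{-1})$. This proves the claim.

Now \eqref{cotlar} and Lemma \ref{haagerup}, applied with $2\theta$, give a constant $C'$ such that
$$\|\Delta_{f,k}(x)\|\leq C'\sum_{m\geq0}(m+1)e^{-\kappa m}\|\one_{S_m}\widehat x\|\quad\text{for all }x\in\M_0.$$
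Each $S_m$ is finite, so the lemma follows by dominated convergence.
\end{proof}

\begin{proposition}\label{separable}
If $\A\subseteq p\M p$ is diffuse, then the set $K_\A$ of $\A$-central functionals in $\Sigma_p$ is norm separable.
\end{proposition}

\begin{proof}
Fix a null sequence $u_n\in\sU(\A)$, and contractions $x_n\in\M_0$ with $\|x_n-u_n\|_2\to0$. Define
$$\psi(T)=\lim_{n\to\omega}\big(\langle T\widehat{x_n},\widehat{x_n}\rangle+\langle T\widehat{x_n^*},\widehat{x_n^*}\rangle\big),\qquad T\in\fA,$$
and let $c\in\fA^{**}$ be the central support of $\psi$. The algebra $c\fA^{**}$ acts faithfully on the separable GNS space of $\psi$, so its predual is separable. It therefore suffices to show that $\varphi(1-c)=0$ for every $\varphi\in K_\A$.

Let $\eta$ be the GNS vector of $\varphi((1-c)\,\cdot)$. It is subtracial, and $\varphi_{u\eta}=\varphi_\eta$ for $u\in\sU(\A)$. Fix $\ve>0$. Approximating $c$ by Kaplansky's theorem, we find a self-adjoint contraction $T\in\fA_0$ with
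$$\|T\eta\|<\ve,\qquad\psi((1-T)^2)<\ve^2.$$
Write $T=\sum_ia_if_i=\sum_j\bar f_ja_j^*$ with $a_i\in\M_0$ and $f_i\in\F$. For $x\in\M_0$, put
$$T_l(x)=\sum_ia_im_{f_i}(x),\qquad T_r(x)=T_l(x^*)^*=\sum_jm'_{\bar f_j}(x)a_j^*.$$
Since $\widehat{T_l(x)}=T\widehat x$, both maps are $\|\cdot\|_2$-contractions. Along $\omega$, each of them moves $x_n$ by less than $\ve$. By \eqref{cotlar},
\begin{equation}\label{fourterms}
\sum_{i,j}a_i\Delta_{f_i,\bar f_j}(x_n)a_j^*=Tx_nT-T_l(x_n)T-TT_r(x_n)+w_n,
\end{equation}
where $w_n=\sum_{i,j}a_i\,m'_{\bar f_j}m_{f_i}(x_n)\,a_j^*$. By Proposition \ref{algebra}(1), each $m'_{\bar f_j}$ commutes with left multiplication by $\M_0$ modulo compact operators on $\ell^2G$. Thus $\|w_n-T_r(T_l(x_n))\|_2\to0$, and so $\lim_\omega\|w_n-u_n\|_2\leq2\ve$.

Apply \eqref{fourterms} to $\eta$ and take the inner product with the subtracial vector $\zeta_n=u_n\eta$. The left side tends to $0$ by Lemma \ref{compact}. Using \eqref{subtr} and $\|T\zeta_n\|=\|T\eta\|<\ve$, we have
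$$|\langle Tx_nT\eta,\zeta_n\rangle|\leq\ve,\qquad|\langle T_l(x_n)T\eta,\zeta_n\rangle|\leq\ve,\qquad|\langle T_r(x_n)\eta,T\zeta_n\rangle|\leq\ve.$$
On the other hand, $\lim_\omega\langle w_n\eta,\zeta_n\rangle$ is within $2\ve$ of $\|\eta\|^2$. Hence $\|\eta\|^2\leq5\ve$. As $\ve$ was arbitrary, $\eta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Assume that $\A\nprec_\M\Ll(H_i)$ for all $i$. In particular, $\A$ is diffuse. Since $\A$ is injective, $E_\A:p\M p\to\A$ extends to a conditional expectation $\Phi:\mathbb B(pL^2(\M))\to\A$. The functional $T\mapsto\tau(\Phi(pTp))$ on $\fA$ belongs to $K_\A$. So $K_\A$ is a nonempty weak$^*$ compact convex set, on which $\mathcal G=\sN_{p\M p}(\A)$ acts by weak$^*$ continuous affine isometries.

We recall why norm separability gives a fixed point. Let $Z\subseteq K_\A$ be a minimal nonempty weak$^*$ closed $\mathcal G$-invariant set, and let $\ve>0$. By Proposition \ref{separable}, $Z$ is covered by countably many closed balls of radius $\ve$. These are weak$^*$ closed, so by Baire's theorem one of them contains a nonempty relatively weak$^*$ open subset of $Z$. By minimality and compactness, finitely many translates of this subset cover $Z$. Thus $Z$ is norm compact. Its isometry group is then compact, and so preserves a probability measure on $Z$. The barycenter of this measure is fixed by $\mathcal G$.

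Hence $\mathcal G''$ admits a central functional in $\Sigma_p$. Since it contains $\A$, it does not intertwine into any $\Ll(H_i)$. By Proposition \ref{dichotomy}, it is amenable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
If $\M=\Ll(G)$ is not solid, there are a diffuse abelian $\A\subseteq\M$ and a nonzero central projection $p$ of $\A'\cap\M$ such that $\Q=(\A'\cap\M)p$ has no amenable direct summand. Theorem \ref{thmA} and Lemma \ref{malnormal}, applied to $\A p$, give $\Q\prec_\M\Ll(H_i)$ for some $i$. So a corner of $\Ll(H_i)$ contains a nonamenable subalgebra with diffuse center, and $\Ll(H_i)$ is not solid.

If $\M$ is not strongly solid, there are a diffuse amenable $\A\subseteq\M$ and a nonzero central projection $p$ of $\sN_\M(\A)''$ such that $\Q=\sN_\M(\A)''p$ has no amenable direct summand. Theorem \ref{thmB} and Lemma \ref{malnormal} give $\Q\prec_\M\Ll(H_i)$ for some $i$. So $H_i$ is not amenable.
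\end{proof}

\section{Regular subalgebras for acylindrically hyperbolic groups}

In this section $G$ is acylindrically hyperbolic, $\B$ is arbitrary, and $\fA=\fA(\mathcal S)$ with $\mathcal S$ as in Section \ref{sec:shadows}. We call a bounded sequence $(u_n)$ in $\M$ \emph{long} if $\lim_\omega\|\one_{B_r}\widehat{u_n}\|=0$ for every $r$. Balls are infinite in general, so a null sequence need not be long. For $f\in\mathcal S$ and $g\in G$, the function $f(\cdot\,g)-f$ is supported in a ball. Hence Lemma \ref{right} applies to every long sequence of unitaries.

\subsection{Products with little cancellation}
Let $\eta$ be a tracial vector in a representation of $\fA$, and let $u_n\in\sU(\M)$. Choose contractions $x_n\in\M_0$ with $\|x_n-u_n\|_2\to0$. We say that $\xi\in\partial\Gamma$ is \emph{generic} for $\eta$ and $(u_n)$ if $G_\xi$ is finite and
$$\lim_{R\to\infty}\|\one_{O_R}\eta\|=0,\qquad\lim_{R\to\infty}\lim_{n\to\omega}\|\one_{O_R}\widehat{u_n^*}\|=0.$$
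Finitely many distinct points have pairwise disjoint shadows for large $R$. Together with Lemma \ref{shadows}, this shows that all but countably many $\xi$ are generic.

Given a generic $\xi$, we call a triple $(R,L,g)$ \emph{admissible} if $L\geq R+2D$ and, with $W=G\setminus O_R$,
\begin{equation}\label{admissible}
\{s\in B_{2R}:sO_L\cap O_L\neq\emptyset\}\subseteq G_\xi,\qquad gW\cup g^{-1}W\subseteq O_L.
\end{equation}
By Lemma \ref{shadows}, every $R$ is part of an admissible triple. For such a triple put
$$\eta'=\lambda_g\one_W\eta,\qquad y_n=m'_{\one_W}(x_n).$$
Then $y_n$ is supported on $W^{-1}$ and $\eta'=\one_{O_L}\eta'$. Since functions commute with $\B$,
\begin{equation}\label{Bbound}
\|b\lambda_h\eta'\|\leq\|b\|_2\quad\text{for all }b\in\B,\ h\in G.
\end{equation}
The sequence $(y_n)$ need not be bounded in operator norm, and $\eta'$ need not be subtracial. Nevertheless, $y_n\eta'$ is close to $u_n\lambda_g\eta$.

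\begin{proposition}\label{product}
Let $\xi$ be generic and $\ve>0$. If $R$ is large enough, then for every admissible triple $(R,L,g)$ we have:
\begin{enumerate}
\item $|\langle w\eta',u\lambda_g\eta\rangle-\tau(u^*w)|\leq\ve\|w\|_2$ for all $w\in\M_0$ and $u\in\sU(\M)$;
\item $\lim_\omega\|y_n-u_n\|_2\leq\ve$ and $\lim_\omega\|y_n\eta'-u_n\lambda_g\eta\|\leq\ve$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $t>0$. For large $R$ we have $\|\one_{O_R}\eta\|\leq t$, and for $\omega$-almost all $n$ we have $\|x_n-u_n\|_2\leq t$ and $\|y_n-x_n\|_2\leq t$. Fix such an $n$ and write $u,x,y$ for $u_n,x_n,y_n$. Since $\|\eta'-\lambda_g\eta\|\leq t$, inequality \eqref{subtr} gives (1) with $t$ in place of $\ve$. In particular,
\begin{equation}\label{inner}
{\rm Re}\,\langle y\eta',u\lambda_g\eta\rangle\geq1-3t.
\end{equation}
It remains to bound $\|y\eta'\|$.

Let $k$ be $\one_W$ or $\one_{O_R}$. Then $k(a)=k(b)$ whenever $(a|b)\geq R$. By \eqref{legs} and \eqref{cotlar}, $\Delta_{k,k}(z)=0$ for every $z\in\M_0$ supported outside $B_{2R}$. So for such $z$ and every subtracial vector $\zeta$,
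$$|\langle zk\zeta,k\zeta\rangle|\leq2\|z\|_2\|k\zeta\|+|\langle m'_km_k(z)\zeta,\zeta\rangle|.$$
We use this twice. For $\zeta=\eta$ and $k=\one_W$ the last term vanishes, so
\begin{equation}\label{first}
|\langle z\one_W\eta,\one_W\eta\rangle|\leq2\|z\|_2.
\end{equation}
Next take $\zeta=\widehat{x^*}\in L^2(\M)$ and $k=\one_{O_R}$. Then $\|k\zeta\|\leq t$. Also $|\langle z'\zeta,\zeta\rangle|=|\tau(z'(x^*x-1))|\leq2t\|z'\|_2$ whenever $\tau(z')=0$. Thus $|\langle zk\zeta,k\zeta\rangle|\leq4t\|z\|_2$. Expanding $\widehat{y^*}=\zeta-k\zeta$, we get
\begin{equation}\label{second}
|\tau(zy^*y)|=|\langle z\widehat{y^*},\widehat{y^*}\rangle|\leq(2t+t+t+4t)\|z\|_2=8t\|z\|_2.
\end{equation}

Write $y^*y=\sum_s\alpha_s\lambda_s$, so that $\|y\eta'\|^2=\sum_s\langle\alpha_s\lambda_s\eta',\eta'\rangle$. Put $F_0=G_\xi\cup gG_\xi g^{-1}$. We split the sum into five parts.
\begin{enumerate}
\item[(a)] The term $s=1$ is at most $\tau(\alpha_1)\leq1$, by \eqref{Bbound}.
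\item[(b)] If $s\in F_0\setminus\{1\}$, then \eqref{Bbound} and the polar decomposition of $\alpha_s$ bound the term by $\|\alpha_s\|_1\leq\|y^*y-1\|_1\leq4t$.
\item[(c)] If $s\notin F_0$ and $s\in B_{2R}$, then $sO_L\cap O_L=\emptyset$, so the term vanishes.
\item[(d)] If $s\notin F_0$ and $g^{-1}sg\in B_{2R}$, then \eqref{admissible} shows that $(g^{-1}sg)g^{-1}W$ and $g^{-1}W$ are disjoint. So $s\notin WW^{-1}$, and $\alpha_s=0$.
\item[(e)] Let $z$ be the sum of the remaining $\alpha_s\lambda_s$. Both $z^*$ and $\lambda_g^*z\lambda_g$ are supported outside $B_{2R}$. By \eqref{second}, $\|z\|_2^2=\tau(z^*y^*y)\leq8t\|z\|_2$. By \eqref{first}, $|\langle z\eta',\eta'\rangle|\leq2\|z\|_2\leq16t$.
\end{enumerate}
Hence $\|y\eta'\|^2\leq1+(8|G_\xi|+16)t$. With \eqref{inner}, this gives $\|y\eta'-u\lambda_g\eta\|^2\leq(8|G_\xi|+22)t$. Now take $t$ small.
\end{proof}

\subsection{Primeness and uniqueness of Cartan subalgebras}

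\begin{proof}[Proof of Theorem \ref{thmD}]
Suppose, for a contradiction, that $\A\nprec_\M\B$. Fix a null sequence $u_n\in\sU(\A)$, with approximants $x_n$ as above.

We first record a consequence of regularity. Let $\eta$ be a tracial vector, and let $(q_F)$ be a net of projections that tends strongly to $0$. Suppose that $\|q_Fuv\eta\|\leq\|q_Fv\eta\|$ for all $u\in\sU(\A)$ and $v\in\sN_\M(\A)$. The span of $\sN_\M(\A)$ is $\|\cdot\|_2$-dense in $\M$, so
\begin{equation}\label{uniform}
\lim_F\sup_{u\in\sU(\A)}\|q_Fu\lambda_g\eta\|=0\quad\text{for every }g\in G.
\end{equation}

\begin{claim}\label{claim1}
There is an $\A$-central state in $\Sigma_1$.
\end{claim}

\noindent\emph{Proof of Claim \ref{claim1}.}
If $\A$ is amenable relative to $\B$, we restrict a central state from $\langle\M,e_\B\rangle$ to $\fA$. Otherwise there is a null sequence $(v_m)$ in $\sU(\A'\cap\M)$. By Lemma \ref{right}, it suffices to show that this sequence is long.

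Let $\Hh\subseteq L^2(\M)^\omega$ be the subspace annihilated by $c_0(G)$. It is invariant under $\ell^\infty G$ and under left and right multiplication by $\M_0$. It contains the tracial vector $\eta=(\widehat{v_m})$. The projection $P=\bigvee_r\one_{B_r}\in\mathbb B(\Hh)$ commutes with all three actions. We must show that $P\eta=0$.

Fix $\ve>0$, a point $\xi$ generic for $\eta$ and $(u_n)$, and a triple as in Proposition \ref{product}. For finite $F\subseteq G$, define a projection in $\mathbb B(\Hh)$ by
$$q_F=P\bigvee\{\one_{hO_Lb}:h\in W^{-1}\setminus F,\ b\in G\}.$$
For each $b$, the set $O_Lb\setminus O_{L-D}$ is finite; pairs of sets with this property also appear in \cite{OTY26}. Indeed, if $a\in O_L$ and $ab\notin O_{L-D}$, then $1\in a^{-1}O_L$ and $b\notin a^{-1}O_{L-D}$, so Lemma \ref{shadows}(1) applies. Hence $\one_{hO_Lb}\leq\one_{hO_{L-D}}$ on $\Hh$. The same lemma gives
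$$\sum_{h\in W^{-1}}\one_{hO_{L-D}}\one_{B_r}\leq C_0(1+r)^2.$$
So for every $\zeta\in\Hh$ and every $r$,
$$\|q_F\one_{B_r}\zeta\|^2\leq\sum_{h\in W^{-1}\setminus F}\|\one_{hO_{L-D}}\one_{B_r}\zeta\|^2\longrightarrow0\quad\text{as }F\uparrow G.$$
As $q_F\leq P$, it follows that $q_F\to0$ strongly.

The projection $q_F$ commutes with right multiplication by $\M_0$. By Kaplansky's theorem, $\|q_F(v\eta w)\|\leq\|q_Fv\eta\|$ for all $v,w\in\sU(\M)$. For $u\in\sU(\A)$ and $v\in\sN_\M(\A)$ we have $uv\eta=v\eta(v^*uv)$. Thus \eqref{uniform} holds.

For $h\in W^{-1}\setminus F$, the projection $P-q_F$ annihilates $\B\lambda_h\eta'$. Since $(u_n)$ is null, \eqref{Bbound} then gives $(P-q_F)y_n\eta'\to0$. By Proposition \ref{product}(2),
$$\|P\eta\|=\lim_{n\to\omega}\|Pu_n\lambda_g\eta\|\leq\ve+\sup_{u\in\sU(\A)}\|q_Fu\lambda_g\eta\|.$$
Letting $F\uparrow G$ and then $\ve\to0$, we get $P\eta=0$.\hfill$\blacksquare$

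\vskip 0.08in
From now on, $\eta$ denotes the GNS vector of an $\A$-central state in $\Sigma_1$. It is tracial, and
\begin{equation}\label{same}
\varphi_{uv\eta}=\varphi_{v\eta}\quad\text{on }\fA'',\quad\text{for all }u\in\sU(\A),\ v\in\sN_\M(\A).
\end{equation}

\begin{claim}\label{claim2}
Every null sequence $(u_n)$ in $\sU(\A)$ is long.
\end{claim}

\noindent\emph{Proof of Claim \ref{claim2}.}
Fix $r$, $\ve>0$, a generic $\xi$, and a triple as in Proposition \ref{product} with $R\geq r$. By \eqref{admissible}, each of the sets $hO_L$, $h\in B_r$, meets at most $|G_\xi|$ members of this family. So the projections $q_F=\bigvee_{h\in B_r\setminus F}\one_{hO_L}\in\fA''$ tend strongly to $0$ as the finite set $F$ increases to $G$. By \eqref{same}, they satisfy \eqref{uniform}.

Let $w_n$ be the part of $x_n$ supported on $B_r\setminus F$. Then $w_n\eta'=q_Fw_n\eta'$. The bounded overlap and \eqref{Bbound} give $\|w_n\eta'\|^2\leq|G_\xi|$. Since $(u_n)$ is null, Proposition \ref{product}(1) yields
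$$\lim_{n\to\omega}\|\one_{B_r}\widehat{u_n}\|^2=\lim_{n\to\omega}\tau(u_n^*w_n)\leq\ve+|G_\xi|^{1/2}\sup_{u\in\sU(\A)}\|q_Fu\lambda_g\eta\|.$$
Let $F\uparrow G$ and then $\ve\to0$.\hfill$\blacksquare$

\vskip 0.08in
The next claim is the north--south dynamics mentioned in Section 2. The limits of functionals in it are weak$^*$ limits in $\fA^*$.

\begin{claim}\label{claim3}
Let $(u_n)$ be a null sequence in $\sU(\A)$, and put $\psi=\lim_\omega\varphi_{\widehat{u_n}}$. If $\xi$, $\ve$ and $(R,L,g)$ are as in Proposition \ref{product}, then
$$\big\|\psi-\lim_{n\to\omega}u_n\cdot\varphi_{\lambda_g\eta}\big\|\leq3\ve.$$
\end{claim}

\noindent\emph{Proof of Claim \ref{claim3}.}
Let $T=\sum_ia_if_i\in\fA_0$ be a contraction, with $a_i\in\M_0$ and $f_i\in\mathcal S$. By Lemma \ref{shadows}(2), for all but finitely many $h\in W^{-1}$ the function $f_i$ takes a constant value $f_i'(h)$ on $hO_L$. For all other $h\in G$, put $f_i'(h)=f_i(h)$. If $h\in W^{-1}$ and $a\in O_L$, then $(h|ha)>|h|-R$ by \eqref{legs}. So $f_i'-f_i$ is supported in a ball.

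Put $w_n=\sum_ia_im_{f_i'}(y_n)$. Since $(u_n)$ is null, \eqref{Bbound} gives $\|Ty_n\eta'-w_n\eta'\|\to0$. Since $(u_n)$ is long, $\lim_\omega\|\widehat{w_n}-T\widehat{y_n}\|=0$; in particular $\lim_\omega\|w_n\|_2\leq1$. By Proposition \ref{product}, consecutive terms in the list
$$\langle Tu_n\lambda_g\eta,u_n\lambda_g\eta\rangle,\qquad\langle w_n\eta',u_n\lambda_g\eta\rangle,\qquad\tau(u_n^*w_n),\qquad\langle T\widehat{u_n},\widehat{u_n}\rangle$$
differ by at most $\ve$ in the limit along $\omega$.\hfill$\blacksquare$

\vskip 0.08in
Let $\mathcal W$ be the norm closed subspace of $(z\fA^{**}z)_*$ consisting of the functionals whose $\sU(\A)$-orbit is relatively weakly compact. For $\chi\in\mathcal W$, the closed convex hull of the orbit contains exactly one fixed point $\mathbb E\chi$, by Ryll-Nardzewski's theorem \cite{RN67}. Its value at $T$ is the unique invariant mean of the weakly almost periodic function $u\mapsto(u\cdot\chi)(T)$. Thus $\mathbb E$ is a linear contraction, and it is constant on the weak closure of each orbit. By weak compactness, this closure equals the weak$^*$ closure in $\fA^*$. Each $v\in\sN_\M(\A)$ preserves $\mathcal W$, and $\mathbb E(v\cdot\chi)=v\cdot\mathbb E\chi$ by uniqueness.

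Let $v,v'\in\sN_\M(\A)$. By \eqref{same}, $|\langle Tuv\eta,uv'\eta\rangle|\leq\|Tv\eta\|$ for all $T\in\fA$ and $u\in\sU(\A)$. So the orbit of $\varphi_{v\eta,v'\eta}$ lies in the weakly compact set $\{\varphi_{v\eta,\zeta}:\|\zeta\|\leq1\}$. By linearity and regularity, $\varphi_{\lambda_g\eta}\in\mathcal W$ for every $g\in G$. Since $\ve$ is arbitrary in Claim \ref{claim3}, it follows that $\psi\in\mathcal W$. In the situation of that claim we obtain
\begin{equation}\label{mean}
\|\mathbb E\psi-\mathbb E\varphi_{\lambda_g\eta}\|\leq3\ve.
\end{equation}

Now fix $v\in\sN_\M(\A)$. The sequence $(vu_nv^*)$ in $\sU(\A)$ is also null. By Claim \ref{claim2} and Lemma \ref{right}, its limit state is $v\cdot\psi$. Choose $\xi$ generic for both sequences. For every $\ve$, Proposition \ref{product} provides one triple that works for both. So \eqref{mean} holds for $\psi$ and for $v\cdot\psi$ with the same $g$. Letting $\ve\to0$, we get
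$$\mathbb E\psi=\mathbb E(v\cdot\psi)=v\cdot\mathbb E\psi.$$
As $\A$ is regular, the state $\mathbb E\psi\in\Sigma_1$ is $\M$-central. Its restriction $\mu$ to $\mathcal S$ is therefore $G$-invariant. Lemma \ref{shadows}(4) with $L=R$ gives $1-\mu(\one_{O_R(\xi)})\leq\mu(\one_{O_R(\xi)})$ for all $\xi$ and $R$. So every shadow has mass at least $1/2$. Since there are three pairwise disjoint shadows, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corE}]
In a decomposition $\M=\A\,\bar\otimes\,\Q$, the subalgebra $\A$ is regular and its relative commutant contains $\Q$. So (1) is Theorem \ref{thmD} for $\B=\mathbb C$.

For (2), take $\B=L^\infty(Y)$. A II$_1$ factor does not intertwine into an abelian algebra, so Theorem \ref{thmD} gives primeness. If $\A$ is a Cartan subalgebra of $\M=L^\infty(Y)\rtimes G$, then it is amenable and regular, so $\A\prec_\M L^\infty(Y)$. Two Cartan subalgebras of a II$_1$ factor that intertwine are unitarily conjugate \cite[Theorem A.1]{Pop06a}.
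\end{proof}

\end{document}
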